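\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bU}{\mathbf U}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bF}{\mathbf f}
\newcommand{\bq}{\mathbf q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\fX}{\mathfrak X}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Airy}{Airy}
\DeclareMathOperator{\Ai}{Ai}
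\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Stationary crossflow vortices]{Stationary crossflow vortices and non-uniqueness of steady three-dimensional boundary layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In two dimensions, shear flows of Prandtl type are locally unique steady solutions of the incompressible and subsonic Navier-Stokes equations when the period is small. We prove that local uniqueness fails for three-dimensional layers with cross flow. For every sufficiently small viscosity, we construct horizontally periodic steady solutions that are arbitrarily close to the shear layer and are driven by the same force. These are the stationary crossflow vortices predicted by Gregory, Stuart and Walker in 1955. The result covers every analytic attached profile whose direction turns monotonically through less than $\pi$, for incompressible fluids and for gases with subsonic cross flow. It also covers the Ekman spiral, which is therefore non-unique at every large Reynolds number. No spectral hypothesis is made. The proof adapts the quasi-compressible reduction and the Stokes regularization of \cite{YZ,LYZ} to a profile with an interior critical layer.
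\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
This paper concerns steady viscous flows in the half-space $\{(x,y)\in\R^2\times\R_+\}$:
\begin{equation}\label{NS}
\begin{cases}
\nabla\cdot(\rho^\nu\bu^\nu)=0,\\
\rho^\nu\bu^\nu\cdot\nabla\bu^\nu+\Omega\rho^\nu\big((\bu_h^\nu)^\perp,0\big)+\nabla P^\nu-\nu\Delta\bu^\nu-\lambda\nu\nabla(\nabla\cdot\bu^\nu)=\rho^\nu\mathbf F^\nu,\\
\bu^\nu|_{y=0}=0.
\end{cases}
\end{equation}
Here $\bu^\nu=(\bu_h^\nu,v^\nu)$ is split into horizontal and vertical parts, $a^\perp=(-a_2,a_1)$, and $\lambda\ge0$. The Coriolis parameter $\Omega\ge0$ may be zero. We write
\[
\rho^\nu=1+m^2p,\qquad P^\nu=\Pi(p),\qquad \Pi\in C^\infty,\quad\Pi(0)=0,\quad\Pi'(0)=1.
\]
For $m>0$ this is a general barotropic gas with sound speed $1/m$ at density one. For $m=0$ it is an incompressible fluid.

A basic question in Prandtl's theory is whether, for small $\nu$, the data single out the boundary layer among nearby steady flows. In two dimensions much is known. G\'erard-Varet and Maekawa \cite{GM} proved that a shear flow $(U(y/\sqrt\nu),0)$ with $U>0$ and $U'(0)>0$ is structurally stable when the period is small. In particular, it is the only steady solution in a ball whose radius is a power of $\nu$. Chen, Wu and Zhang \cite{CWZ} allowed larger periods under a spectral condition. Li, Yang and Zhang \cite{LYZ} treated compressible flows at all subsonic Mach numbers, using the quasi-compressible-Stokes iteration of Yang and Zhang \cite{YZ}. For layers that depend on $x$, see Guo and Iyer \cite{GI}. In three dimensions, Guo, Li, Ma and Zhang \cite{GLMZ} recently justified the steady expansion for axisymmetric flows in a short pipe.

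A three-dimensional layer usually has \emph{cross flow}: the direction of the velocity changes with the distance to the wall. This happens on swept wings, on rotating disks and in the Ekman layer. Experiments on such flows show rows of vortices that do not move relative to the wall \cite{GSW,Fa,SRW}. Gregory, Stuart and Walker \cite{GSW} explained them by an inviscid argument: in a suitable direction, the projected profile vanishes at an inflection point, and so carries a neutral wave of speed zero. Hall \cite{Ha} computed viscous corrections by formal asymptotics, and Lilly \cite{Li} studied the Ekman layer numerically. To our knowledge, the existence of these vortices as solutions of the Navier-Stokes equations has not been proved.

The closest rigorous results are time-dependent. Liu, Wang and Yang \cite{LWY} showed that cross flow makes the unsteady Prandtl system linearly ill-posed. Liu, Ma, Wu and Zhang \cite{LMWZ} constructed growing modes of the linearized incompressible Navier-Stokes equations around generic three-dimensional layers. Travelling waves were obtained by bifurcation from two-dimensional boundary layers by Bian, Grenier and Iooss \cite{BGI}, and from compressible Poiseuille flow by Kagei and Nishida \cite{KN}. Iooss, Nielsen and True \cite{INT} studied time-periodic bifurcation from the Ekman flow, with numerical input on the spectrum. In these bifurcation results the speed or frequency is an unknown, and it cannot be removed by a change of frame because the wall is at rest. {\it Our aim is to construct the stationary vortices for all small viscosities, and thus to show that the two-dimensional uniqueness theory does not extend to layers with cross flow.}

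\subsection{Main results}
Let $\bU\in C^\infty([0,\infty);\R^2)$ satisfy
\begin{equation}\label{U}
\bU(0)=0,\qquad \bU(Y)\to\bU(\infty)\in\R^2,\qquad \p_Y^j\bU(Y)\to0\quad(j\ge1)\quad\text{as }Y\to\infty.
\end{equation}
With $Y=y/\sqrt\nu$, the shear layer $p=0$, $\bu_s=(\bU(Y),0)$ solves \eqref{NS} with
\begin{equation}\label{F}
\mathbf F^\nu=\big(-\bU''(Y)+\Omega\,\bU^\perp(Y),0\big).
\end{equation}
This force is never perturbed below. Write $a\wedge b=a^\perp\cdot b$. The cross flow is measured by $J=\bU\wedge\bU'$. We assume that there is a height $Y_0>0$ with the following properties.
\begin{itemize}
\item[(C1)] $J(Y_0)\ne0$, and $J'$ takes both signs in every neighborhood of $Y_0$.
\item[(C2)] The function $V_0=\bU(Y_0)\wedge\bU/|\bU(Y_0)|$ has no zero in $(0,\infty]$ other than $Y_0$, and $V_0'(0)\neq0$.
\item[(C3)] $m\sup|V_0|<1$.
\end{itemize}
Examples are given in Remark \ref{rmk}. Let $A_0=1-m^2V_0^2$. By Lemma \ref{Ray0}, the Dirichlet operator
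\begin{equation}\label{H}
\mathcal H=-\p_Y(A_0^{-1}\p_Y)+\frac{(A_0^{-1}V_0')'}{V_0}\quad\text{on }\R_+
\end{equation}
has a negative lowest eigenvalue $-\alpha_0^2$, with $\alpha_0>0$. Let $\phi_0>0$ be its eigenfunction, normalized by $\max\phi_0=1$. For $z$ near $Y_0$, set $\mathbf n(z)=\bU(z)^\perp/|\bU(z)|$. Finally, $\T=\R/2\pi\mathbb Z$.

\begin{theorem}[Stationary crossflow vortices]\label{T1}
Assume \eqref{U} and {\rm(C1)--(C3)}. There is $N>0$ such that for every $\tau>0$ the following holds for all sufficiently small $\nu>0$ and all $s\in(0,\nu^N]$. There are $\alpha,z$ with $|\alpha-\alpha_0|+|z-Y_0|\le\tau$, and a solution $(p,\bu^\nu)$ of \eqref{NS}, \eqref{F} that depends only on
\[
\xi=\alpha\,\mathbf n(z)\cdot x/\sqrt\nu\in\T\qquad\text{and}\qquad Y=y/\sqrt\nu,
\]
such that
\begin{align}
\|v^\nu-2s\alpha_0\phi_0(Y)\sin\xi\|_{L^\infty}&\le\tau s,\label{shape}\\
\|\bu^\nu-\bu_s\|_{L^\infty}+\big\|\big(p,v^\nu,\nabla_{\xi,Y}(\bu^\nu-\bu_s)\big)\big\|_{H^2(\T\times\R_+)}&\le\nu^{-N/2}s.\label{size}
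\end{align}
As $Y\to\infty$, $p$ and $v^\nu$ decay exponentially, and $\bu^\nu_h-\bU$ converges exponentially to a constant vector. This vector is zero if $\Omega>0$. Solutions with different values of $s$ are not translates of each other.
\end{theorem}

\begin{remark}\label{rmk}
\begin{itemize}
\item[(i)] Suppose that $\bU$ is real analytic and attached, that is, $\bU'(0)\ne0$ and $\bU\ne0$ on $(0,\infty]$. If its direction turns strictly monotonically through a total angle less than $\pi$, then (C1) and (C2) hold, however weak the cross flow is. See Section \ref{App}.
\item[(ii)] Condition (C3) is empty for $m=0$, and it holds whenever $m\sup|\bU|<1$. It involves only the component across the vortices, so the outer flow may be supersonic.
\item[(iii)] For $\Omega=0$ the mean horizontal velocity is required to be bounded, but its limit is not prescribed. The same convention is used in \cite{GM,LYZ}.
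\item[(iv)] We do not optimize $N$, and we do not prove continuity in $s$. Profiles for which (C2) fails because of additional critical layers are not covered.
\end{itemize}
\end{remark}

Non-uniqueness also occurs on any given torus, no matter how small, after an arbitrarily small rotation of the profile.

\begin{theorem}[Failure of structural stability]\label{T2}
Assume \eqref{U} and {\rm(C1)--(C3)}, and let $L>0$. There are $\nu_j\to0$ and plane rotations $R_j\to\mathrm{Id}$ with the following property. For $\nu=\nu_j$ and the profile $R_j\bU$, the problem \eqref{NS}, \eqref{F} on $(\R/2\pi L\mathbb Z)^2\times\R_+$ has a solution different from the shear layer, for which the left side of \eqref{size} is at most $\nu_j^{\,j}$.
\end{theorem}

For $\Omega=2$ and the Ekman spiral
\begin{equation}\label{Ek}
\bU(Y)=(1-e^{-Y}\cos Y,\ e^{-Y}\sin Y),
\end{equation}
the force \eqref{F} is constant. When $m=0$ it is just the geostrophic pressure gradient, so no artificial forcing is involved. The Reynolds number of the layer is $\nu^{-1/2}$.

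\begin{corollary}[Non-uniqueness of the Ekman layer]\label{CE}
Let $\Omega=2$ and $0\le m\le3$, and let $\bU$ be given by \eqref{Ek}. For every sufficiently small $\nu$, the problem \eqref{NS}, \eqref{F} has uncountably many horizontally periodic solutions, distinct modulo translations, that converge exponentially to the geostrophic flow $(1,0,0)$ as $y\to\infty$. They are steady rolls. As $\nu\to0$, the angle between their axes and the geostrophic flow can be taken to converge to $\frac\pi2-Y_0\approx15.9^\circ$, where $Y_0\in(0,\frac\pi2)$ solves $e^{Y_0}\cos Y_0=1$.
\end{corollary}

\subsection{Strategy of proof}
We look for flows that are invariant in the direction of $\bU(z)$. The component $V=\bU\cdot\mathbf n(z)$ of the profile vanishes at the wall and at $Y=z$. Since the wave speed must be zero, the complex dispersion relation has to be solved by means of the two real parameters $(\alpha,z)$.

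\smallskip
(i) \underline{\it Quasi-compressible reduction.} The key idea of \cite{YZ,LYZ} is to introduce a stream function for the linearized mass flux and to eliminate the density by the tangential momentum equation. In the subsonic regime this leaves a scalar equation of Orr-Sommerfeld type. Those papers modify the viscous terms to achieve this. We keep the true vorticity as a second unknown, which makes the reduction exact. The estimates of \cite{LYZ} rely on $V>0$, which fails here. Instead we split the vorticity into a critical layer, a regular part and a wall sublayer. This shows that the viscous problem is a perturbation of size $O(\nu^{1/12})$ of a Rayleigh form, uniformly in the frequency range where diffusion does not dominate. The correction of a slip solution by an Airy sublayer follows \cite{GM,CLWZ}.

\smallskip
(ii) \underline{\it Stokes regularization.} The reduction requires the continuity equation to be homogeneous. As in \cite{LYZ}, we first remove its source by solving a Stokes system without the stretching terms. One such step suffices here. We obtain bounds that are polynomial in $\nu^{-1}$, once a rank-one term is added to the first Fourier mode.

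\smallskip
(iii) \underline{\it Nonlinear problem.} The continuity equation loses a derivative. We keep its transport term in a modified linear problem, as in \cite{KN,LYZ}, and iterate on the effective viscous flux, in the spirit of \cite{NP}. It remains to cancel the rank-one term. The real part of this condition changes sign with $\alpha-\alpha_0$, and its imaginary part changes sign with $J'(z)$. The solution and the parameters are therefore found together, by a fixed point argument of Poincar\'e-Miranda type. No transversality is needed.

\medskip
{\bf Notations:} We write $\e=\sqrt\nu$, which is always assumed small. Constants $C,c$, and those implicit in $\lesssim$, are independent of $\e$, of the frequency and of $z$. The symbol $C_\e$ denotes a constant of the form $C\e^{-M}$, with $M$ independent of these quantities and of $\tau$. On $\R_+$, $\|\cdot\|$ and $\langle f,g\rangle=\int f\bar g\,dY$ are the $L^2$ norm and inner product. For $k>0$ we set
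\[
\Delta_k=\p_Y^2-k^2,\qquad \nabla_kf=(f',kf),\qquad\|f\|_{j,k}^2=\sum_{l\le j}k^{2(j-l)}\|\p_Y^lf\|^2.
\]
The dual norm of $(H^1_0,\|\cdot\|_{1,k})$ is $\|\cdot\|_{-1,k}$. We expand $f=\sum f_n(Y)e^{in\xi}$, and put $\|f\|_{H^j_\eta}=\|e^{\eta Y}f\|_{H^j}$.

\section{Reformulation and the zero mode}\label{S2}
\subsection{The perturbation equations}
Let $\mathbf t=\bU(z)/|\bU(z)|$, $\mathbf n=\mathbf t^\perp$, $V=\bU\cdot\mathbf n$ and $W=\bU\cdot\mathbf t$. Then
\begin{equation}\label{gamma}
V(z)=0,\qquad V'(z)=\frac{J(z)}{|\bU(z)|},\qquad\gamma:=V''(z)=\frac{J'(z)}{|\bU(z)|}.
\end{equation}
We set $\bu_h^\nu=(V+u)\mathbf n+(W+w)\mathbf t$ and $v^\nu=v$, with unknowns depending on $(\xi,Y)$. Write
\[
\bu=(u,v,w),\quad\bv=(u,v),\quad\p_X=\alpha\p_\xi,\quad\nabla=(\p_X,\p_Y),\quad D=\dv\bv.
\]
Then \eqref{NS}, \eqref{F} becomes
\begin{equation}\label{NL}
\cL(p,\bu)=\big(-m^2\dv(p\bv),\ \mathbf N(p,\bu)\big),\qquad\bu|_{Y=0}=0.
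\end{equation}
Here $\cL=\cL_S+\cC$, with
\[
\cL_S(p,\bu)=\begin{pmatrix}
D+m^2V\p_Xp\\
V\p_Xu+\p_Xp-\e\Delta u-\e\lambda\p_XD+\e\Omega w\\
V\p_Xv+\p_Yp-\e\Delta v-\e\lambda\p_YD\\
V\p_Xw-\e\Delta w-\e\Omega u
\end{pmatrix},\qquad
\cC(p,\bu)=\begin{pmatrix}0\\V'v+\e m^2V''p\\0\\W'v+\e m^2W''p\end{pmatrix},
\]
and
\[
\mathbf N=-m^2p\big(V\p_X\bu+v(V',0,W')+\e\Omega(w,0,-u)\big)-(1+m^2p)\,\bv\cdot\nabla\bu-\big(\nabla(\Pi(p)-p),0\big).
\]
Let $\fX_j$ be the Hilbertian space of real fields with $\bu|_{Y=0}=0$ and
\[
\|\bu\|_{\fX_j}=\|\nabla_{\xi,Y}\bu\|_{H^{j-1}_\eta}+\|v\|_{L^2_\eta}<\infty.
\]
The weight $\eta$ will satisfy $\eta^{-1}\le C_\e$. If $\bu\in\fX_j$, its non-zero modes lie in $H^j_\eta$, and $(u_0,w_0)$ converges exponentially to a constant. In particular $\|\bu\|_{L^\infty}\le C_\e\|\bu\|_{\fX_2}$. Every term of $\mathbf N$ contains a factor $p$ or $\nabla\bu$. Since $H^2$ is an algebra acting on $H^1$, we have
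\begin{equation}\label{quad}
\|\mathbf N(p,\bu)\|_{H^1_\eta}+\|p\bv\|_{H^2_\eta}\le C_\e\big(\|p\|_{H^2_\eta}+\|\bu\|_{\fX_3}\big)^2
\end{equation}
whenever the norms on the right are at most $1$.

We introduce the vorticity and the effective viscous flux:
\[
\omega=\p_Yu-\p_Xv,\qquad G=p-\kappa D,\qquad\kappa=(1+\lambda)\e,\qquad b=\kappa m^2.
\]
Let $\cL_k$ be $\cL$ with $\p_X$ replaced by $ik$, $k>0$. If $\cL_k(p,\bu)=(g,\bF)$, then the first three equations read
\begin{gather}
(1+ibkV)p=G+\kappa g,\label{pG}\\
ikG-\e\omega'=r_1,\qquad G'+ik\e\omega=r_2,\label{CR}
\end{gather}
where $r_1=f_1-ikVu-V'v-\e\Omega w-\e m^2V''p$ and $r_2=f_2-ikVv$. Moreover,
\begin{equation}\label{dc}
(u\pm iv)'=\pm k(u\pm iv)+\omega\pm iD.
\end{equation}
Multiplying the equation with the upper sign by $e^{-kY}$ and using the no-slip condition gives
\begin{equation}\label{moment}
\int_0^\infty e^{-kY}\omega\,dY=-i\int_0^\infty e^{-kY}D\,dY.
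\end{equation}

\subsection{The zero mode}
\begin{lemma}\label{zero}
Let $\eta>0$ be small and $j\in\{0,1\}$. Let $q\in H^2_\eta(\R_+)$ with $q(0)=0$, and $\bF\in H^j_\eta(\R_+)^3$. The system $\cL(p,\bu)=(q',\bF)$ has a unique $\xi$-independent solution in $H^1_\eta\times\fX_2$, and
\[
\|p\|_{H^1_\eta}+\|v\|_{H^2_\eta}+\|(G,u',w')\|_{H^{j+1}_\eta}\le C\e^{-1}\eta^{-2}\big(\|q\|_{H^2_\eta}+\|\bF\|_{H^j_\eta}\big).
\]
If $\Omega>0$, then $u,w\in L^2_\eta$.
\end{lemma}
\begin{proof}
The first and third equations give $v=q$, $G=-\int_Y^\infty f_2$ and $p=G+\kappa q'$. The function $Z=u+iw$ is bounded, vanishes at $0$, and solves
\[
-Z''-i\Omega Z=F:=\e^{-1}\big(f_1+if_3-(V'+iW')v\big)-m^2(V''+iW'')p.
\]
If $\Omega=0$, then $Z'=\int_Y^\infty F$, and we use $\|\int_Y^\infty F\|_{L^2_\eta}\le\eta^{-1}\|F\|_{L^2_\eta}$. If $\Omega>0$, let $\Lambda^2=-i\Omega$ with $\Re\Lambda>0$. Then
\[
Z=\frac1{2\Lambda}\int_0^\infty\big(e^{-\Lambda|Y-t|}-e^{-\Lambda(Y+t)}\big)F(t)\,dt,
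\]
and Young's inequality applies for $\eta\le\frac12\Re\Lambda$. Higher derivatives are read off from the equations.
\end{proof}

\section{Compressible Rayleigh and Airy equations}\label{S3}
Choose $\zeta\in C_c^\infty(0,\infty)$, equal to $1$ near $Y_0$, whose support is an interval on which $V_0'\neq0$. By (C1)--(C3), there is a compact interval $I$ around $Y_0$, with $\zeta=1$ near $I$, such that for all $z\in I$
\begin{equation}\label{V}
c\le\frac{|V(Y)|}{\min\{Y,|Y-z|,1\}}\le C,\qquad |V'|\ge c\ \text{ on }\{0\}\cup\supp\zeta,\qquad A:=1-m^2V^2\ge c.
\end{equation}
From now on $z\in I$.

\subsection{The Rayleigh form}
Set $B=(V''-\gamma\zeta)/V$. By \eqref{gamma} and \eqref{V}, the function $\min\{Y,1\}B$ is bounded, and it depends continuously on $z$ in $L^\infty$. Hardy's inequality gives $\|B\phi\|\lesssim\|\phi\|_{H^1}$ for $\phi\in H^1_0$. Define
\[
\cT\varphi=\lim_{t\to0^+}\int\frac{\zeta\varphi}{V-it}\,dY=\mathrm{p.v.}\!\int\frac{\zeta\varphi}{V}\,dY+i\pi\frac{\varphi(z)}{|V'(z)|}.
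\]
Let $\Phi\in H^1(\R)$ be the compactly supported function given by $\Phi(V(Y))=\zeta\varphi/|V'|$ for $Y\in\supp\zeta$, and by zero elsewhere. Let $\widehat\Phi(\theta)=\int e^{-it\theta}\Phi(t)\,dt$. Since $(V-it)^{-1}=i\int_0^\infty e^{-iV\theta-t\theta}d\theta$, we have
\begin{equation}\label{TF}
\cT\varphi=i\int_0^\infty\widehat\Phi(\theta)\,d\theta,\qquad|\cT\varphi|\lesssim\|\Phi\|_{H^1}\lesssim\|\varphi\|_{H^1(\supp\zeta)}.
\end{equation}
The Rayleigh form on $H^1_0(\R_+)$ is
\begin{equation}\label{R}
\cR_{k,z}(\phi,\psi)=\int_0^\infty\Big\{\frac{\phi'\bar\psi'-m^2VV'(\phi\bar\psi)'}{A}+\Big(k^2+B+\frac{m^2V'^2}{A}\Big)\phi\bar\psi\Big\}dY+\gamma\,\cT(\phi\bar\psi).
\end{equation}
It satisfies
\begin{equation}\label{ImR}
\Im\cR_{k,z}(\phi,\phi)=\pi\gamma\,\frac{|\phi(z)|^2}{|V'(z)|}.
\end{equation}
At $z=Y_0$ we have $\gamma=0$, by (C1). The identity
\[
\Big(\frac{m^2VV'}{A}\Big)'+\frac{V''}V+\frac{m^2V'^2}A=\frac{(A^{-1}V')'}{V}
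\]
shows that $\cR_{k,Y_0}$ is the form of $\mathcal H+k^2$. The difference $\cR_{k,z}-\cR_{k,Y_0}$ does not depend on $k$, and its norm as a form on $H^1_0$ tends to $0$ as $z\to Y_0$.

The next lemma is the classical inviscid observation of \cite{GSW}, in compressible form.

\begin{lemma}\label{Ray0}
The bottom of the spectrum of $\mathcal H$ is a negative, simple and isolated eigenvalue, with a positive eigenfunction.
\end{lemma}
\begin{proof}
The potential in \eqref{H} is $O(1+Y^{-1})$ and tends to $0$ at infinity. It therefore defines a compact form on $H^1_0$, and the negative spectrum is discrete. The function $\varphi=V_0\mathbf 1_{[0,Y_0]}\in H^1_0$ satisfies $\cR_{0,Y_0}(\varphi,\varphi)=0$. If $\mathcal H\ge0$, then $\varphi$ would be a minimizer, hence a $C^1$ solution of $\mathcal H\varphi=0$ on $(0,\infty)$. This contradicts $V_0'(Y_0)\ne0$. Simplicity and positivity of the ground state are standard.
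\end{proof}

Fix a real function $\beta\in C_c^\infty(0,\infty)$ with $\langle\phi_0,\beta\rangle=1$.

\begin{proposition}\label{Ray}
For every small $\tau>0$ there are a rectangle $Q=[\alpha_-,\alpha_+]\times[z_-,z_+]$, a sign $\varsigma\in\{\pm1\}$ and $c_0>0$ with the following properties. For $(\alpha,z)\in Q$ we have $|\alpha-\alpha_0|+|z-Y_0|\le\tau$ and
\begin{equation}\label{coer}
\Re\cR_{n\alpha,z}(\phi,\phi)+\mathbf 1_{n=1}|\langle\phi,\beta\rangle|^2\ge c\|\phi\|_{1,n\alpha}^2\qquad(n\ge1,\ \phi\in H^1_0).
\end{equation}
The solution $\phi_{\alpha,z}\in H^1_0$ of
\begin{equation}\label{pen}
\cR_{\alpha,z}(\phi,\psi)+\langle\phi,\beta\rangle\langle\beta,\psi\rangle=\langle\beta,\psi\rangle\qquad\text{for all }\psi\in H^1_0
\end{equation}
satisfies $\|\phi_{\alpha,z}-\phi_0\|_{H^1}\le\tau$. The function $\ell(\alpha,z)=\langle\phi_{\alpha,z},\beta\rangle$ satisfies
\begin{equation}\label{signs}
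\pm\Re(\ell-1)\le-c_0\ \text{ on }\{\alpha=\alpha_\pm\},\qquad\pm\varsigma\Im\ell\le-c_0\ \text{ on }\{z=z_\pm\}.
\end{equation}
\end{proposition}
\begin{proof}
First take $z=Y_0$. We have $\cR_{k,Y_0}(\phi,\phi)\ge(k^2-\alpha_0^2)\|\phi\|^2$ and $\cR_{k,Y_0}(\phi,\phi)\ge c\|\phi'\|^2-C\|\phi\|^2$. Hence $\cR_{k,Y_0}\ge c\|\cdot\|_{1,k}^2$ for $k\ge\frac32\alpha_0$. For $k=\alpha_0$, write $\phi=a\phi_0+\tilde\phi$ with $\tilde\phi\perp\phi_0$. The form controls $\|\tilde\phi\|_{H^1}^2$, and $|a|\le|\langle\phi,\beta\rangle|+C\|\tilde\phi\|$. This proves \eqref{coer} at $(\alpha_0,Y_0)$, and by perturbation in a neighborhood of that point.

By the Lax-Milgram theorem, \eqref{pen} is uniquely solvable there. Also $\phi_{\alpha,z}\to\phi_0$ in $H^1$ as $(\alpha,z)\to(\alpha_0,Y_0)$. In a smaller neighborhood we thus have $\|\phi_{\alpha,z}-\phi_0\|_{H^1}\le\tau$ and $|\phi_{\alpha,z}(z)|\ge c$.

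For $z=Y_0$ the problem is real and symmetric. Hence $\ell$ is real, $\ell(\alpha_0,Y_0)=1$, and $\p_\alpha\ell=-2\alpha\|\phi_{\alpha,Y_0}\|^2<0$. Fix $\alpha_-<\alpha_0<\alpha_+$ close to $\alpha_0$. The first condition in \eqref{signs} then holds for all $z$ close enough to $Y_0$. Taking $\psi=\phi_{\alpha,z}$ in \eqref{pen} and using \eqref{ImR}, we get
\[
\Im\ell=-\pi\gamma\,|\phi_{\alpha,z}(z)|^2/|V'(z)|.
\]
By \eqref{gamma} and (C1), there are $z_-<z_+$ arbitrarily close to $Y_0$ at which $\gamma$ has opposite signs. This gives the second condition.
\end{proof}

\subsection{Estimates on Airy solutions}
Let $k\ge\alpha_0/2$, and set
\[
\delta=(\e/k)^{1/3},\qquad\sigma=|V|+\delta,\qquad\Airy(\omega)=V\omega+i\delta^3\Delta_k\omega,\qquad[\omega]=\|\omega\|+\delta^2\|\sigma^{-1}\nabla_k\omega\|.
\]
By \eqref{V},
\begin{equation}\label{sig}
\|\sigma^{-1}\psi\|\lesssim\delta^{-1/2}\|\psi\|_{H^1},\qquad\|\zeta\sigma^{-j}\|\lesssim\delta^{1/2-j}\quad(j\ge1).
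\end{equation}

\begin{lemma}\label{Airy}
Let $F=\sigma F_1+\delta^2F_2'$ with $F_1,F_2\in L^2$. The equation $\Airy(\omega)=F$ has a unique solution $\omega=\cS F\in H^1_0$, and
\begin{equation}\label{A1}
[\cS F]\lesssim\|F_1\|+\|F_2\|.
\end{equation}
Moreover, for $h\in L^2$ and $\psi\in H^1_0$,
\begin{equation}\label{A2}
|\langle\cS(Vh)-h,\psi\rangle|\lesssim\delta^{1/2}\|h\|\|\psi\|_{1,k}.
\end{equation}
\end{lemma}
\begin{proof}
Let $M\ge1$ and $R=|V-iM\delta|$. For $\omega\in H^1_0$ put
\[
\mathcal E=\|V\omega/R\|^2+M\delta^4\|\nabla_k\omega/R\|^2.
\]
The set $\{|V|\le\delta\}$ lies in two intervals of length $O(\delta)$, each of which contains a subinterval of length $\delta$ where $|V|\ge\delta$. Poincar\'e's inequality on these intervals gives
\[
\|\omega\|^2\lesssim\int_{|V|\ge\delta}|\omega|^2+\delta^2\int_{|V|\le C\delta}|\omega'|^2\lesssim M^2\mathcal E.
\]
Integrating by parts, we find
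\[
\Re\int\frac{\Airy(\omega)\,\bar\omega}{V-iM\delta}=\mathcal E+\Re\, i\delta^3\!\int\frac{V'\omega'\bar\omega}{(V-iM\delta)^2}.
\]
The last term is at most $C\delta^2M^{-1}\|\omega'/R\|\|\omega\|\le CM^{-1/2}\mathcal E$ in modulus. Fix $M$ so that this is at most $\mathcal E/2$. Then $R$ is comparable to $\sigma$, and $\mathcal E$ to $[\omega]^2$. Also
\[
\Big|\int\frac{F\bar\omega}{V-iM\delta}\Big|\lesssim(\|F_1\|+\|F_2\|)[\omega].
\]
Multiplication by $(V+iM\delta)^{-1}$ is an automorphism of $H^1_0$. So the Lax-Milgram theorem gives existence, uniqueness and \eqref{A1}.

For \eqref{A2}, let $\omega=\cS(Vh)$ and $\tilde\psi=\psi/(V+i\delta)$. Since $V(\omega-h)=-i\delta^3\Delta_k\omega$, we have
\[
\langle\omega-h,\psi\rangle=i\delta^3\langle\nabla_k\omega,\nabla_k\tilde\psi\rangle-i\delta\langle\omega-h,\tilde\psi\rangle.
\]
By \eqref{sig}, $\|\tilde\psi\|+\|\sigma\nabla_k\tilde\psi\|\lesssim\delta^{-1/2}\|\psi\|_{1,k}$. Now \eqref{A2} follows from $[\omega]\lesssim\|h\|$.
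\end{proof}

\subsection{The critical layer and the wall sublayer}
\begin{lemma}\label{crit}
There is a smooth function $\omega_c$, supported in $\supp\zeta$, such that
\begin{gather}
\|\sigma^{-1}(\Airy(\omega_c)-\zeta)\|\lesssim\delta^{1/2}+k^2\delta^{3/2},\qquad\|\omega_c'\|\lesssim\delta^{-3/2},\label{c1}\\
\Big|\int\omega_c\varphi\,dY-\cT\varphi\Big|\lesssim\delta^{1/2}\|\varphi\|_{H^1(\supp\zeta)}.\label{c2}
\end{gather}
\end{lemma}
\begin{proof}
The function $H(t)=i\int_0^\infty e^{-it\theta-\theta^3/3}d\theta$ satisfies $tH+iH''=1$. Integration by parts gives $|H^{(j)}(t)|\lesssim(1+|t|)^{-1-j}$. Let $\delta_c=\delta|V'(z)|^{2/3}$ and $\omega_c=\zeta\,\delta_c^{-1}H(V/\delta_c)$. Then
\[
\Airy(\omega_c)-\zeta=i\zeta\Big(\frac{V'^2}{V'(z)^2}-1\Big)H''+i\frac{\delta^3}{\delta_c^2}\zeta V''H'+i\frac{\delta^3}{\delta_c^2}\big(2\zeta'V'H'+\delta_c\zeta''H\big)-ik^2\delta^3\omega_c,
\]
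where $H$ and its derivatives are evaluated at $V/\delta_c$. On $\supp\zeta$ we have $|V'^2-V'(z)^2|\lesssim|V|$, and on $\supp\zeta'$ we have $\sigma\ge c$. So the right side is $O(\delta^3\sigma^{-2}+k^2\delta^3\sigma^{-1})$. Also $|\omega_c'|\lesssim\sigma^{-2}$. Integrating over $\supp\zeta$ gives \eqref{c1}.

With $\Phi$ as in \eqref{TF}, we have $\int\omega_c\varphi=i\int_0^\infty e^{-\delta_c^3\theta^3/3}\widehat\Phi\,d\theta$. Hence the left side of \eqref{c2} is at most
\[
\int_0^\infty\min\{1,\delta_c^3\theta^3\}|\widehat\Phi|\,d\theta\lesssim\delta^{1/2}\|\theta\widehat\Phi\|_{L^2}.\qedhere
\]
\end{proof}

We fix the constant
\[
K=8(1+\|\bU'\|_{L^\infty}).
\]
If $k\ge\alpha_0/2$ and $\e k^2=(k\delta)^3\le K$, then
\begin{equation}\label{regime}
k\delta\lesssim1,\qquad\e^{1/2}\lesssim\delta\lesssim\e^{1/3},\qquad bk\lesssim k^2\delta^3\lesssim\delta.
\end{equation}

\begin{lemma}\label{wall}
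Let $\e k^2\le K$. Suppose that $\omega_b\in H^1(\R_+)$ and $\Airy(\omega_b)=0$. Put $\mathfrak m=|\int_0^\infty e^{-kY}\omega_b\,dY|$. Then
\[
\|\omega_b'\|\lesssim\delta^{-3/2}\mathfrak m,\qquad|\langle\omega_b,\psi\rangle|\lesssim\delta^{1/2}\mathfrak m\|\psi\|_{H^1}\quad(\psi\in H^1_0).
\]
\end{lemma}
\begin{proof}
\underline{\it Step 1. The model sublayer.} For $\mu\ge0$ let
\[
a_\mu(t)=\Ai\big(e^{i\pi/6}(t-i\mu^2)\big)\big/\Ai\big(e^{-i\pi/3}\mu^2\big).
\]
The denominator does not vanish, because the zeros of $\Ai$ are negative. We have $ta_\mu+i\Delta_\mu a_\mu=0$ and $a_\mu(0)=1$. For bounded $\mu$, $|a_\mu|+|a_\mu'|\lesssim e^{-t}$.

We claim that the continuous function $\mathcal M(\mu)=\int_0^\infty e^{-\mu t}a_\mu\,dt$ has no zero. First, $\mathcal M(0)=e^{-i\pi/6}/(3\Ai(0))$. For $\mu>0$, let $\Psi$ be the exponentially decaying solution of $\Delta_\mu\Psi=a_\mu$ with $\Psi(0)=0$. Then $\Psi'(0)=-\mathcal M(\mu)$. If this number were zero, we would get
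\[
0=\Re\int(t\Delta_\mu\Psi+i\Delta_\mu^2\Psi)\bar\Psi\,dt=-\int t\big(|\Psi'|^2+\mu^2|\Psi|^2\big)dt,
\]
which is impossible.

\underline{\it Step 2. The true sublayer.} Let $\delta_w=\delta|V'(0)|^{-1/3}$ and $\mu=k\delta_w\lesssim1$. Put $a^0(Y)=a_\mu(Y/\delta_w)$ if $V'(0)>0$, and take the complex conjugate if $V'(0)<0$. Then $\Airy(a^0)=(V-V'(0)Y)a^0$. By \eqref{A1}, the function $a^1=-\cS\Airy(a^0)$ satisfies
\[
[a^1]\lesssim\delta^{-1}\|Y^2a^0\|\lesssim\delta^{3/2}.
\]
The uniqueness in Lemma \ref{Airy} gives $\omega_b=\omega_b(0)(a^0+a^1)$. By Step 1,
\[
\Big|\int e^{-kY}(a^0+a^1)\Big|\ge\delta_w|\mathcal M(\mu)|-C\delta^{3/2}\ge c\delta.
\]
Thus $|\omega_b(0)|\lesssim\mathfrak m/\delta$. Finally, $\|(a^0+a^1)'\|\lesssim\delta^{-1/2}$. Since $|\psi(Y)|\le Y^{1/2}\|\psi'\|$, we also have $|\langle a^0+a^1,\psi\rangle|\lesssim\delta^{3/2}\|\psi\|_{H^1}$.
\end{proof}

\section{Quasi-compressible reduction}\label{S4}
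We now compare the linearized system with the Rayleigh form when the continuity equation is homogeneous.

\begin{proposition}\label{QC}
Let $k\ge\alpha_0/2$ and $\e k^2\le K$. Let $\bF$ and $\chi$ belong to $L^2$, and suppose that $(p,\bu)\in H^1\times(H^2\cap H^1_0)^3$ solves
\[
\cL_k(p,\bu)=(0,\ f_1,\ f_2+V\chi,\ f_3).
\]
Put $\phi=iv/k$ and $E_0=\|\phi\|_{1,k}+\|\chi\|+\delta^{-5/2}\|\bF\|$. Then $\|p\|\lesssim E_0$, and
\begin{equation}\label{main}
|\cR_{k,z}(\phi,\psi)-\langle\chi,\psi\rangle|\lesssim\delta^{1/2}E_0\|\psi\|_{1,k}\qquad(\psi\in H^1_0).
\end{equation}
\end{proposition}
\begin{proof}
Set $E=E_0+\|p\|$.

\underline{\it Step 1. Derivation of the equations.} The continuity equation says that $\phi$ is an effective stream function:
\begin{equation}\label{stream}
v=-ik\phi,\qquad u=\phi'-m^2Vp,\qquad D=-ikm^2Vp,\qquad\omega=u'-k^2\phi.
\end{equation}
In particular $\|u\|\lesssim E$. The equations \eqref{CR} become
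\begin{align}
Vu-V'\phi+G+i\delta^3\omega'&=r:=\frac{f_1}{ik}+i\delta^3(\Omega w+m^2V''p),\label{mom1}\\
G'+k^2V\phi+ik^2\delta^3\omega&=f_2+V\chi.\label{mom2}
\end{align}
From \eqref{pG}, \eqref{stream} and \eqref{mom1} we obtain
\begin{equation}\label{pres}
Ap=V'\phi-V\phi'-ibkVp-i\delta^3\omega'+r.
\end{equation}
Differentiating \eqref{mom1} and subtracting \eqref{mom2} gives
\[
\Airy(\omega)=V''\phi+m^2VV'p-V\chi+r'-f_2.
\]
We write this as
\begin{equation}\label{vort}
\Airy(\omega)=\gamma\phi(z)\zeta+Vh+r'-f_2,\qquad h=B\phi+m^2V'p-\chi+\gamma\zeta\,\frac{\phi-\phi(z)}V.
\end{equation}
Hardy's inequality at $0$ and at $z$ gives $\|h\|\lesssim E$.

The last equation of the system is
\[
\Airy(w)=W'\phi+\frac{f_3}{ik}-i\delta^3(\Omega u-m^2W''p).
\]
By \eqref{A1} and \eqref{sig}, $\|w\|\lesssim\delta^{-1/2}E$. Therefore
\begin{equation}\label{r}
\|r\|\lesssim\delta^{5/2}E.
\end{equation}

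\underline{\it Step 2. Decomposition of the vorticity.} Write $\omega=\gamma\phi(z)\omega_c+\omega_1+\omega_2+\omega_b$, where
\[
\omega_1=\cS(Vh),\qquad\omega_2=\cS\big(r'-f_2-\gamma\phi(z)(\Airy(\omega_c)-\zeta)\big).
\]
By \eqref{vort}, $\omega_b\in H^1$ and $\Airy(\omega_b)=0$. We have $|\phi(z)|\lesssim k^{-1/2}E$. So \eqref{A1}, \eqref{c1}, \eqref{regime} and \eqref{r} give
\begin{equation}\label{om12}
[\omega_1]\lesssim E,\qquad[\omega_2]\lesssim\big(\delta^{1/2}+(k\delta)^{3/2}\big)E\lesssim(k\delta)^{1/2}E\lesssim E.
\end{equation}
The no-slip condition enters through \eqref{moment}:
\[
\Big|\int e^{-kY}\omega\Big|=km^2\Big|\int e^{-kY}Vp\Big|\lesssim k\|Ye^{-kY}\|\|p\|\lesssim E.
\]
By \eqref{om12}, $|\int e^{-kY}(\omega_1+\omega_2)|\lesssim E$. Since $\supp\zeta$ is away from the wall, \eqref{TF} and \eqref{c2} give $|\int e^{-kY}\omega_c|\lesssim1$. Hence Lemma \ref{wall} applies to $\omega_b$ with $\mathfrak m\lesssim E$.

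\underline{\it Step 3. The density.} The bounds on the four pieces give $\|\omega'\|\lesssim\delta^{-2}E$. Insert this in \eqref{pres}, and use \eqref{regime}, \eqref{r} and $A\ge c$. We obtain
\begin{equation}\label{papp}
\|p-A^{-1}(V'\phi-V\phi')\|+\|u-A^{-1}(\phi'-m^2VV'\phi)\|\lesssim\delta E.
\end{equation}
Thus $\|p\|\lesssim E_0+\delta E$, and so $E\lesssim E_0$.

\underline{\it Step 4. The weak formulation.} Let $\psi\in H^1_0$. By \eqref{om12},
\[
|\langle\omega_2,\psi\rangle|\lesssim(k\delta)^{1/2}k^{-1}E\|\psi\|_{1,k}\lesssim\delta^{1/2}E\|\psi\|_{1,k}.
\]
Together with \eqref{A2}, \eqref{c2} and Lemma \ref{wall}, this yields
\begin{align*}
\langle\omega,\psi\rangle&=\gamma\phi(z)\cT\bar\psi+\langle h,\psi\rangle+O\big(\delta^{1/2}E\|\psi\|_{1,k}\big)\\
&=\gamma\cT(\phi\bar\psi)+\langle B\phi+m^2V'p-\chi,\psi\rangle+O\big(\delta^{1/2}E\|\psi\|_{1,k}\big).
\end{align*}
On the other hand, \eqref{stream} gives $\langle u,\psi'\rangle+k^2\langle\phi,\psi\rangle+\langle\omega,\psi\rangle=0$. Substituting \eqref{papp} for $u$ and $p$ and comparing with \eqref{R}, we obtain \eqref{main}.
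\end{proof}

\section{Stokes regularization and solvability of the linear system}\label{S5}
Fix $\tau$ and the rectangle $Q$ of Proposition \ref{Ray}, and let $(\alpha,z)\in Q$. Define
\[
\cP\bu=\Big(0,\ 0,\ 2\Re\big(\langle iv_1/\alpha,\beta\rangle e^{i\xi}\big)V\beta,\ 0\Big).
\]
On the mode $n\ge1$, this adds $\mathbf 1_{n=1}\langle iv/\alpha,\beta\rangle V\beta$ to the equation for $v$. Negative modes are obtained by complex conjugation.

\begin{proposition}\label{modes}
Let $n\ge1$ and $k=n\alpha$. For $g\in H^1$ and $\bF\in(L^2)^3$, the system $(\cL_k+\cP)(p,\bu)=(g,\bF)$ has a unique solution in $H^1\times(H^2\cap H^1_0)^3$, and
\begin{equation}\label{modeest}
\|p\|_{1,k}+\|\bu\|_{2,k}\le C_\e\big(\|g\|_{1,k}+\|\bF\|\big).
\end{equation}
If $n=1$, $g=0$ and $\bF=(0,V\beta,0)$, then
\begin{equation}\label{conv}
\|iv/\alpha-\phi_{\alpha,z}\|_{H^1}\lesssim\e^{1/6}.
\end{equation}
\end{proposition}
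\begin{proof}
\underline{\it Step 1. The Stokes system.} The operator $\cL_{S,k}$ is bounded from $L^2\times(H^1_0)^3$ to $L^2\times(H^{-1})^3$. Let $\cL_{S,k}(p,\bu)=(g,\bF)$. Pair with $(p,\bu)$ and take real parts. The transport, pressure and Coriolis terms drop out, so
\begin{equation}\label{en}
\e\|\bu\|_{1,k}^2\le\|\bF\|_{-1,k}\|\bu\|_{1,k}+\|g\|\|p\|.
\end{equation}
To bound $p$, solve $\Delta_k\Psi=p$ with $\Psi'(0)=0$, and set
\[
\boldsymbol\varphi=(ik\Psi,\Psi')-\Psi(0)\big(ik(Ye^{-kY})',\ k^2Ye^{-kY}\big).
\]
Then $\boldsymbol\varphi\in(H^1_0)^2$, $ik\varphi_1+\varphi_2'=p$ and $\|\boldsymbol\varphi\|_{1,k}\lesssim\|p\|$. Testing the equations for $u,v$ with $\boldsymbol\varphi$ gives
\begin{equation}\label{pr}
\|p\|\lesssim\|\bF\|_{-1,k}+\|\bu\|_{1,k}.
\end{equation}
Consequently
\begin{equation}\label{weak}
\|p\|+\|\bu\|_{1,k}\le C_\e\big(\|g\|+\|\bF\|_{-1,k}\big).
\end{equation}
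Up to the signs of $p$ and $g$, the adjoint is the same system with $(V,\Omega)$ replaced by $(-V,-\Omega)$. It obeys the same bound, so $\cL_{S,k}$ is an isomorphism.

By \eqref{U}, $\cC+\cP$ is compact between the same spaces. Hence $\cL_k+\cP$ is Fredholm of index zero, and it suffices to prove a priori estimates.

\underline{\it Step 2. Regularity.} Consider a weak solution of either system, with $g\in H^1$ and $\bF\in L^2$. We regard $\cP\bu$ as part of the force. By \eqref{CR}, $G$ and $\omega$ are in $H^1$. Then $p\in H^1$ by \eqref{pG}, $D=(p-G)/\kappa\in H^1$, and $\bv\in H^2$ by \eqref{dc}. The last equation gives $w\in H^2$. The same identities give
\[
\|p\|_{1,k}+\|\bu\|_{2,k}\le C_\e\big(\|g\|_{1,k}+\|\bF\|+k\|p\|+k\|\bu\|_{1,k}\big).
\]
Thus \eqref{modeest} follows from
\begin{equation}\label{goal}
\|p\|+\|\bu\|_{1,k}\le C_\e\big(\|g\|+k^{-1}\|\bF\|\big).
\end{equation}

\underline{\it Step 3. High frequencies, $\e k^2\ge K$.} Here $n\ge2$, so $\cP$ is absent. By the choice of $K$,
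\[
\|\cC(p,\bu)\|_{-1,k}\le k^{-1}\|\cC(p,\bu)\|\le\frac\e8\|\bu\|_{1,k}+C\e^{3/2}\|p\|.
\]
Move $\cC$ to the right side. It is absorbed first in \eqref{pr} and then in \eqref{en}, and \eqref{goal} follows.

\underline{\it Step 4. Low and middle frequencies, $\e k^2\le K$.} Now $k+\delta^{-1}\le C_\e$. Let $(p_S,\bu_S)$ solve the Stokes system with data $(g,\bF)$. The difference $(\tilde p,\tilde\bu)=(p-p_S,\bu-\bu_S)$ solves
\[
(\cL_k+\cP)(\tilde p,\tilde\bu)=-(\cC+\cP)(p_S,\bu_S)=:(0,\tilde\bF),\qquad\|\tilde\bF\|\le C_\e(\|g\|+\|\bF\|).
\]
Apply Proposition \ref{QC} with $\phi=i\tilde v/k$, $\chi=-\mathbf 1_{n=1}\langle\phi,\beta\rangle\beta$ and $\psi=\phi$. By \eqref{coer},
\[
\|\phi\|_{1,k}\lesssim\delta^{1/2}\big(\|\phi\|_{1,k}+\delta^{-5/2}\|\tilde\bF\|\big).
\]
Hence $\|\tilde v\|+\|\tilde p\|\le C_\e\|\tilde\bF\|$. This controls $(\cC+\cP)(\tilde p,\tilde\bu)$ in $L^2$, and \eqref{weak} gives \eqref{goal}.

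\underline{\it Step 5. Proof of \eqref{conv}.} Apply Proposition \ref{QC} with $\chi=(1-\langle\phi,\beta\rangle)\beta$ and no other force. It shows that $\phi=iv/\alpha$ satisfies \eqref{pen} up to an error $O(\e^{1/6}(1+\|\phi\|_{H^1})\|\psi\|_{H^1})$. Take $\psi=\phi-\phi_{\alpha,z}$ and use \eqref{coer}.
\end{proof}

\begin{corollary}\label{lin}
There is $M_0$ such that the following holds if $\eta\le\e^{M_0}$ and $\eta^{-1}\le C_\e$. Let $\bq\in(H^2_\eta)^2$ and $\bF\in(L^2_\eta)^3$ be real fields on $\T\times\R_+$, with $\bq|_{Y=0}=0$. Then
\begin{equation}\label{linpen}
(\cL+\cP)(p,\bu)=(\dv\bq,\bF)
\end{equation}
has a unique solution in $H^1_\eta\times\fX_2$, and
\[
\|p\|_{H^1_\eta}+\|\bu\|_{\fX_2}\le C_\e\big(\|\bq\|_{H^2_\eta}+\|\bF\|_{L^2_\eta}\big).
\]
\end{corollary}
\begin{proof}
Conjugation by $e^{\eta Y}$ changes $\cL_k+\cP$ by an operator of norm $O(\eta)$ between the norms in \eqref{modeest}, uniformly in $k$. By a Neumann series, \eqref{modeest} holds with the weight $e^{\eta Y}$ if $M_0$ is large. Sum over $n\neq0$ and use Lemma \ref{zero}.
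\end{proof}

From now on $\eta=\e^{M_0}$.

\section{Nonlinear problem}\label{S6}
\subsection{Modified linear system and higher order estimates}
In terms of $G$, the nonlinear continuity equation reads
\begin{equation}\label{tr}
p+b\big(V\p_Xp+\dv(p\bv)\big)=G.
\end{equation}
The following lemma is standard; compare \cite{BdV}.

\begin{lemma}\label{transport}
Let $\|\bu\|_{\fX_3}\le1$ and $G\in H^2_\eta$. Then \eqref{tr} has a solution with $\|p\|_{H^2_\eta}\le2\|G\|_{H^2_\eta}$, and it is unique in $H^1_\eta$.
\end{lemma}
\begin{proof}
The function $\tilde p=e^{\eta Y}p$ solves $\tilde p+\mathbf a\cdot\nabla\tilde p+a_0\tilde p=e^{\eta Y}G$, where $\mathbf a=b(V+u,v)$ and $a_0=b(\dv\bv-\eta v)$. The field $\mathbf a$ is bounded and vanishes on the wall. Moreover $\nabla\mathbf a$ is $O(\e)$ in $W^{1,\infty}+H^2$, and $a_0$ is $O(\e)$ in $H^2$. The $L^2$ energy estimate gives uniqueness.

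For smooth coefficients and data, integration along the flow of $\mathbf a$ gives a solution in $H^3$, since the derivatives of that flow grow at an exponential rate $O(\e)$. Differentiate the equation up to twice and use $H^2\subset L^\infty$ and $H^1\subset L^4$ in the commutators. This gives $\|\tilde p\|_{H^2}\le\|G\|_{H^2_\eta}+C\e\|\tilde p\|_{H^2}$. The general case follows by approximation and weak compactness.
\end{proof}

The source $\dv(p\bv)$ lies only in $H^1_\eta$. The next proposition recovers the lost derivative, using the fact that $V$ and $\bv$ vanish on the wall.

\begin{proposition}\label{gain}
Let $\bu,G,p$ be as in Lemma \ref{transport}, and let $\bF\in(H^1_\eta)^3$. Let $(p^*,\bu^*)$ solve \eqref{linpen} with $\bq=-m^2p\bv$. Put $G^*=p^*-\kappa D^*$ and $\mathfrak e=\|\bF\|_{H^1_\eta}+\|G\|_{H^2_\eta}\|\bu\|_{\fX_3}$. Then
\begin{gather}
(1+bV\p_X)(p^*-p)=G^*-G,\label{diff}\\
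\|G^*\|_{H^2_\eta}\le\tfrac12\|G\|_{H^2_\eta}+C_\e\mathfrak e,\qquad\|\bu^*\|_{\fX_3}\le C_\e\big(\|G\|_{H^2_\eta}+\mathfrak e\big).\label{gainest}
\end{gather}
\end{proposition}
\begin{proof}
The first equation of \eqref{linpen} gives $G^*=p^*+bV\p_Xp^*+b\dv(p\bv)$. Subtracting \eqref{tr} proves \eqref{diff}. Corollary \ref{lin} gives $\|p^*\|_{H^1_\eta}+\|\bu^*\|_{\fX_2}\le C_\e\mathfrak e$. So the right sides $r=(r_1,r_2)$ of \eqref{CR}, with $\cP\bu^*$ included in $f_2$, have non-zero modes bounded by $C_\e\mathfrak e$ in $H^1_\eta$.

\underline{\it Step 1. Estimate of $G^*$ and $\omega^*$.} Consider a mode $n\ge1$, omit the index $n$, and let all norms carry the weight $e^{\eta Y}$. Since $\eta\le k/2$, Young's inequality gives, for $a\in H^1_\eta$ and $j\le2$,
\begin{equation}\label{ode}
\|a\|_{j+1,k}\lesssim\|a'-ka\|_{j,k},\qquad\|a\|_{j+1,k}\lesssim\|a'+ka\|_{j,k}+k^{j+1/2}|a(0)|.
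\end{equation}
By \eqref{CR}, the functions $a_\pm=G^*\pm i\e\omega^*$ satisfy $a_\pm'\pm ka_\pm=r_2\mp ir_1$. Hence $\|a_-\|_{2,k}\lesssim\|r\|_{1,k}$. Multiply the equation for $a_+$ by $e^{-kY}$, integrate, and use \eqref{moment}:
\[
a_+(0)=2k\int e^{-kY}a_-+4k\e\int e^{-kY}D^*-\int e^{-kY}(r_2-ir_1).
\]
Since $D^*=-ikm^2Vp^*+ikq_1+q_2'$ and $|V|\lesssim Y$, we have
\[
\Big|\int e^{-kY}D^*\Big|=k\Big|\int e^{-kY}(-im^2Vp^*+iq_1+q_2)\Big|\lesssim k^{-1/2}\big(\|p^*\|+\|\bq/Y\|\big).
\]
By \eqref{diff}, $\|p^*\|\le\|p\|+\|G\|+\|G^*\|$. Therefore \eqref{ode} yields
\[
\|G^*\|_{2,k}+\e\|\omega^*\|_{2,k}\le C\|r\|_{1,k}+C\e k^2\big(\|p\|+\|G\|+\|G^*\|+\|\bq/Y\|\big).
\]
The term with $G^*$ on the right is finite and can be absorbed. Since $\bv/Y=\int_0^1(\p_Y\bv)(\xi,tY)\,dt$, we have $\|\bv/Y\|_{H^2}\le2\|\p_Y\bv\|_{H^2}$. So $\|\bq/Y\|_{H^2_\eta}\lesssim\mathfrak e$. Sum over the modes and use Lemma \ref{zero} with $j=1$. We obtain
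\[
\|G^*\|_{H^2_\eta}+\e\|\omega^*\|_{H^2_\eta}\le C\e\|G\|_{H^2_\eta}+C_\e\mathfrak e.
\]

\underline{\it Step 2. Estimate of $\bu^*$.} Apply Lemma \ref{transport} with $\bv=0$ to \eqref{diff}. It gives $\|p^*\|_{H^2_\eta}\lesssim\|G\|_{H^2_\eta}+\|G^*\|_{H^2_\eta}$, and hence a bound on $D^*=(p^*-G^*)/\kappa$ in $H^2_\eta$. The non-zero modes of $\bv^*$ are then bounded in $H^3_\eta$ by \eqref{dc} and \eqref{ode}. Those of $w^*$ are bounded in $H^3_\eta$ by its equation, which is a Dirichlet problem for $\e\Delta$ with source in $H^1_\eta$. For the zero mode, use $\p_Yv_0^*=D_0^*$ and Lemma \ref{zero}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S62}
Let $\bF_s=(0,2s\cos\xi\,V\beta,0)$. Given $(G,\bu,\alpha,z)$ with $(G,\bu)$ small and $(\alpha,z)\in Q$, let $p$ solve \eqref{tr}. Let $(p^*,\bu^*,G^*)$ be given by Proposition \ref{gain} with $\bF=\bF_s+\mathbf N(p,\bu)$. Define
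\[
\ell^*=s^{-1}\langle iv_1^*/\alpha,\beta\rangle,\qquad(\alpha^*,z^*)=\pi_Q\big(\alpha+\Re(\ell^*-1),\ z+\varsigma\Im\ell^*\big),
\]
where $\pi_Q$ is the nearest point projection onto $Q$. We show that the map
\[
\mathcal F(G,\bu,\alpha,z)=(G^*,\bu^*,\alpha^*,z^*)
\]
has a fixed point, and that the fixed point solves \eqref{NL}.

\underline{\it Step 1. An invariant set.} Put $\mathfrak n=\|G\|_{H^2_\eta}+\|\bu\|_{\fX_3}$. By \eqref{quad} and \eqref{gainest}, there is $C_1=C_\e\ge1$ such that, for $\mathfrak n\le\frac12$,
\[
\|G^*\|_{H^2_\eta}\le\tfrac12\|G\|_{H^2_\eta}+C_1(s+\mathfrak n^2),\qquad\|\bu^*\|_{\fX_3}\le C_1\big(\|G\|_{H^2_\eta}+s+\mathfrak n^2\big).
\]
Let
\[
\mathcal K=\big\{\|G\|_{H^2_\eta}\le4C_1s,\ \|\bu\|_{\fX_3}\le6C_1^2s\big\}\times Q.
\]
If $s\le\nu^N$ with $N$ large, then on $\mathcal K$ we have $\mathfrak n^2\le100C_1^4s^2\le s$. Hence $\mathcal F(\mathcal K)\subset\mathcal K$.

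\underline{\it Step 2. Continuity.} In the weak topology, $\mathcal K$ is convex, compact and metrizable. Take a weakly convergent sequence in $\mathcal K$. The corresponding $p$, $p^*$, $G^*$ and $\bu^*$ are bounded in $H^2_\eta$, $H^1_\eta$, $H^2_\eta$ and $\fX_3$ respectively, so they converge weakly along a subsequence. By Rellich's theorem, $p$ converges in $H^1_{\rm loc}\cap L^\infty_{\rm loc}$ and $\bu$ converges in $H^2_{\rm loc}$. We may therefore pass to the limit in \eqref{tr} and \eqref{linpen}. The uniqueness in Lemma \ref{transport} and Corollary \ref{lin} identifies the limits. Thus $\mathcal F$ is continuous, and the Schauder-Tychonoff theorem gives a fixed point.

\underline{\it Step 3. Removal of the rank-one term.} At the fixed point $G^*=G$, so \eqref{diff} gives $p^*=p$. Hence
\begin{equation}\label{fix}
\cL(p,\bu)+\cP\bu=\big(-m^2\dv(p\bv),\ \mathbf N(p,\bu)+\bF_s\big).
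\end{equation}
By Corollary \ref{lin} and \eqref{quad}, $\bu$ differs by at most $C_\e s^2$ in $\fX_2$ from the solution of \eqref{linpen} with data $(0,\bF_s)$. That solution contains only the modes $\pm1$, and it is described by \eqref{conv}. Therefore
\begin{equation}\label{close}
|\ell^*-\ell(\alpha,z)|+\big\|s^{-1}v-2\Re(-i\alpha\phi_{\alpha,z}e^{i\xi})\big\|_{L^\infty}\le C\e^{1/6}+C_\e s.
\end{equation}
For $N$ large and $\nu$ small, the right side is less than $\min\{c_0,\tau\}$.

If $\alpha=\alpha_-$, then \eqref{signs} and \eqref{close} give $\Re(\ell^*-1)>0$. This forces $\alpha^*>\alpha$, which is impossible at a fixed point. The other three sides of $Q$ are excluded in the same way. So $(\alpha,z)$ is interior to $Q$, and the equation $(\alpha^*,z^*)=(\alpha,z)$ gives $\ell^*=1$. This means that $\cP\bu=(0,\bF_s)$, and \eqref{fix} reduces to \eqref{NL}.

Estimate \eqref{shape} follows from \eqref{close} and Proposition \ref{Ray}, after $\tau$ is replaced by a fixed small multiple of itself. Estimate \eqref{size} follows from the definition of $\mathcal K$, after increasing $N$. The behavior at infinity follows from $(p,\bu)\in H^2_\eta\times\fX_3$ and Lemma \ref{zero}. Finally, $v_1\ne0$, so the solution determines $\alpha$ through its minimal period. It then determines $s=|\langle v_1,\beta\rangle|/\alpha$, which is invariant under translations. \qed

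\subsection{Proof of Theorem \ref{T2}}
Choose $\mathbf k_j\in L^{-1}\mathbb Z^2$ with $|\mathbf k_j|\to\infty$ and $\mathbf k_j/|\mathbf k_j|\to\mathbf n(Y_0)$. Repeat Section \ref{S62} with $\e$ replaced by the function $\e(\alpha)=\alpha/|\mathbf k_j|$. On $Q$ this function is continuous, small, and varies by at most a factor $2$. Thus $\eta$, $C_1$ and $s$ can be chosen once for all $(\alpha,z)\in Q$, and the three steps are unchanged.

Let $\tau=\tau_j\to0$ slowly enough, and take $s=s_j$ so small that the required bound holds. We obtain parameters $(\alpha_j,z_j)\to(\alpha_0,Y_0)$ and a non-trivial solution with
\[
\nu_j=\alpha_j^2/|\mathbf k_j|^2,\qquad\xi=|\mathbf k_j|\,\mathbf n(z_j)\cdot x.
\]
Let $R_j$ be the rotation that takes $\mathbf n(z_j)$ to $\mathbf k_j/|\mathbf k_j|$. Then $R_j\to\mathrm{Id}$. The problem \eqref{NS}, \eqref{F} is covariant under horizontal rotations. The rotated solution has the profile $R_j\bU$ and depends on $x$ only through $\mathbf k_j\cdot x$. It is therefore $2\pi L$-periodic in $x_1$ and $x_2$. \qed

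\section{Appendix: verification of the structural conditions}\label{App}
\subsection{Monotonically turning profiles}
Let $\bU$ be as in Remark \ref{rmk}(i). Write $\bU=|\bU|(\cos\Theta,\sin\Theta)$. The angle $\Theta$ extends continuously to $[0,\infty]$, and $\Theta(0)$ is the angle of $\bU'(0)$. It is strictly monotone, and its range has length less than $\pi$. So (C2) holds for every choice of $Y_0>0$.

The function $J=|\bU|^2\Theta'$ is not identically zero, and it vanishes at $0$ and at infinity. Let $Y_0$ be a maximum point of $|J|$. By analyticity, $J$ is not constant on any interval. Hence there are points arbitrarily close to $Y_0$, on both sides, where $|J|<|J(Y_0)|$. The mean value theorem gives (C1). The same argument applies to a smooth profile if $J$ is not constant on any interval.

\subsection{Proof of Corollary \ref{CE}}
For \eqref{Ek}, a direct computation gives
\[
-\bU''+2\bU^\perp=(0,2),\qquad J'=2e^{-2Y}(1-e^Y\cos Y).
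\]
The function $t+\log\cos t$ is strictly concave on $[0,\frac\pi2)$, vanishes at $0$ with positive slope, and tends to $-\infty$. It therefore has exactly one other zero $Y_0$, which is simple. So $J'$ changes sign at $Y_0$. Using $e^{-Y_0}=\cos Y_0$, we find
\[
\bU(Y_0)=\sin Y_0\,(\sin Y_0,\cos Y_0),\qquad V_0(Y)=e^{-Y_0}\big(e^{Y_0-Y}\cos(Y_0-Y)-1\big).
\]
Thus $V_0$ has simple zeros at $0$ and $Y_0$, is positive between them, and is negative on $(Y_0,\infty]$. Together with \eqref{gamma}, this proves (C1) and (C2).

For $t\le Y_0$ we have $-0.07\le e^t\cos t\le1.56$, so $\sup|V_0|\le1.07e^{-Y_0}$. Since $e^{5/4}\cos\frac54>1$, we have $Y_0>\frac54$, and hence $\sup|V_0|<\frac13$. So (C3) holds for $m\le3$. Theorem \ref{T1} applies with $\Omega=2$. Its solutions are invariant in the direction of $\bU(z)$, and $z$ is as close to $Y_0$ as we wish when $\nu$ is small. \qed

\end{document}
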